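\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\var}{var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Optimal Randomized Consensus with Single-Writer Registers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider wait-free consensus among $n$ asynchronous processes that communicate through atomic registers and are scheduled by a strong adaptive adversary. If all processes may write to a common register, then the expected cost is known to be $\Theta(n)$ steps per process and $\Theta(n^2)$ steps in total. If every register has a single writer, then the best known bounds date from the early 1990s: $O(n\log^2 n)$ steps per process, due to Aspnes and Waarts, and $O(n^2\log n)$ steps in total, due to Bracha and Rachman.

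We close both gaps by giving a single-writer protocol with $O(n)$ expected steps per process. Its main component is a shared coin that takes $O(n)$ steps per process in the worst case and gives each of its two values to all processes with probability at least $1/2-\delta$, for any fixed $\delta>0$. The coin does not try to end the voting at the right moment. Instead, every vote carries a time stamp obtained by sampling, and each process works out afterwards which votes came first.
\end{abstract}

\section{Introduction}

This paper determines, up to constant factors, the step complexity of randomized wait-free consensus with single-writer registers against a strong adversary. One protocol attains the optimal bound both for each individual process and for all processes together.

In the consensus problem, $n$ processes start with private inputs and have to agree on one of them. In an asynchronous system where a process may crash, no deterministic protocol achieves this, whether the processes exchange messages~\cite{FLP} or read and write shared registers~\cite{LA}. Randomization removes the obstacle~\cite{BenOr,Abrahamson}, and the number of steps that it requires has been studied ever since; see the survey~\cite{survey}.

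The classical protocols use \emph{single-writer} registers, which everybody can read but only the owner can modify. Bracha and Rachman~\cite{BR} obtained $O(n^2\log n)$ expected steps in total, and Aspnes and Waarts~\cite{AW} obtained $O(n\log^2 n)$ expected steps per process. Attiya and Censor~\cite{AC} later proved that $\Omega(n^2)$ steps in total are necessary, and they gave a matching protocol. The cost per process was then lowered to $O(n\log n)$ by Aspnes, Attiya and Censor~\cite{AAC} and to the optimal $O(n)$ by Aspnes and Censor~\cite{AsC}. These three protocols rely on \emph{multi-writer} registers, and the standard simulation of such a register by single-writer registers takes $\Theta(n)$ steps per operation. This left open whether the optimal bounds can be reached with single-writer registers. To our knowledge, the bounds of~\cite{BR,AW} have not been improved in that model.

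\begin{center}
\begin{tabular}{llll}
\hline
Protocol & Registers & Steps per process & Steps in total\\
\hline
Bracha, Rachman~\cite{BR} & single-writer & $O(n^2\log n)$ & $O(n^2\log n)$\\
Aspnes, Waarts~\cite{AW} & single-writer & $O(n\log^2 n)$ & $O(n^2\log^2 n)$\\
Attiya, Censor~\cite{AC} & multi-writer & $O(n^2)$ & $O(n^2)$\\
Aspnes, Attiya, Censor~\cite{AAC} & multi-writer & $O(n\log n)$ & $O(n^2)$\\
Aspnes, Censor~\cite{AsC} & multi-writer & $O(n)$ & $O(n^2)$\\
Theorem~\ref{thm:consensus} & single-writer & $O(n)$ & $O(n^2)$\\
\hline
\end{tabular}
\end{center}

\paragraph{Example: voting.}
We first explain informally where the difficulty lies. The protocols above generate a common random bit by voting. Processes publish random signs with certain weights until the squared weights add up to a threshold, say $1$, and then they return the sign of the weighted sum. At the threshold this sum is nearly Gaussian. The adversary can withhold only one vote per process, and for suitable weights this is too little to overcome a Gaussian margin.

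The trouble is that the processes must notice that the threshold has been reached. A multi-writer bit lets one process tell everybody. Without it, a process has to read all $n$ registers to be sure, and it can afford this only a constant number of times. In between, the votes keep coming. Moreover, a process running alone must reach the threshold within $O(n)$ steps, so its weights have to grow, and then the surplus votes can swamp the original margin. Finally, different processes see different parts of the surplus.

Our protocol lets the surplus arise and discards it afterwards. With probability close to one, all processes recover almost the same number, namely the value that the sum had when the threshold was reached.

\subsection{Model \& Results}

There are $n\ge2$ processes, numbered $1,\dots,n$. They share atomic registers, each of which can be written by one fixed process and read by all. An execution is a sequence of \emph{events}. In an event, one process reads a register, writes a register, or makes a private random draw. Reads and writes are called \emph{steps}, and local computation is free. Before each event, the \emph{strong adversary} chooses the process that acts. It knows the entire history, including all draws made so far, but not the outcomes of future draws. In particular, it may delay a process between a draw and the step that depends on it. It may also stop scheduling any set of processes forever.

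In a \emph{binary consensus protocol} every process has an input in $\{-1,1\}$ and may decide on a value, after which it halts. In every execution, all decisions must be equal, and each decision must be the input of a process that has already started. We write $T_p$ for the number of steps of process $p$. Our main result is the following.

\begin{theorem}\label{thm:consensus}
There is a constant $C$ such that for every $n$ there is a binary consensus protocol with single-writer registers that satisfies, for all inputs and every strong adversary,
\[
 \Prob\Big(\max_{1\le p\le n}T_p>Ckn\Big)\le 2^{-k},\qquad k=1,2,\dots
\]
In particular, $\E[\max_pT_p]=O(n)$ and $\E[\sum_pT_p]=O(n^2)$.
\end{theorem}

Attiya and Censor~\cite{AC} proved that for every wait-free randomized binary consensus protocol using read/write registers, even multi-writer ones, there are inputs and a strong adversary with $\E[\sum_pT_p]=\Omega(n^2)$. Some process then has $\E[T_p]=\Omega(n)$. Together with Theorem~\ref{thm:consensus} this gives the exact orders.

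\begin{corollary}\label{cor:tight}
With single-writer registers and a strong adversary, the expected step complexity of wait-free binary consensus is $\Theta(n)$ per process and $\Theta(n^2)$ in total.
\end{corollary}

The restriction to two values is not essential.

\begin{corollary}\label{cor:multi}
Consensus on inputs from an arbitrary set can be solved against a strong adversary with single-writer registers and $O(n)$ expected steps per process, provided that a register can hold an input.
\end{corollary}

As usual since the work of Aspnes and Herlihy~\cite{AH}, we obtain consensus from a shared coin.

\begin{definition}
A \emph{shared coin with agreement probability $\alpha$} is a protocol without inputs in which processes return values in $\{-1,1\}$, and which has the following property. For every strong adversary and each $z\in\{-1,1\}$, with probability at least $\alpha$ no process returns $-z$.
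\end{definition}

An agreement probability above $1/2$ is impossible for a protocol that terminates. Our second main result comes arbitrarily close to this value at linear cost.

\begin{theorem}\label{thm:coin}
For every $\delta>0$ there is a constant $C_\delta$ such that for every $n$ there is a shared coin with agreement probability $1/2-\delta$ in which every process takes at most $C_\delta n$ steps in every execution. It uses one single-writer register per process, whose size is polylogarithmic in $n$.
\end{theorem}

\paragraph{Further Related Work.}
Several ingredients of our protocol are known. Shared coins based on voting, and their use for consensus, are due to Aspnes and Herlihy~\cite{AH}. Bracha and Rachman~\cite{BR} introduced the comparison of every view with a common core of votes. Growing weights, the use of the accumulated variance as a clock, and the analysis by a martingale central limit theorem come from Aspnes and Waarts~\cite{AW}. A termination bit is used by Saks, Shavit and Woll~\cite{SSW} and by Attiya and Censor~\cite{AC}; our flags are a single-writer substitute for it. The closest earlier work is that of Aspnes and Censor~\cite{AsC}, who estimate the accumulated variance with a sampling-based approximate counter in order to end the voting in time. What we add is to attach estimates to the votes, to recover the order of the votes from them scale by scale, and to show that the adversary can bias these estimates only a little.

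Shared coins with small bias were constructed earlier at a higher cost, for instance in~\cite{A93}. Before~\cite{AC}, Aspnes~\cite{A98} proved a lower bound of $\Omega(n^2/\log^2n)$ on the number of local coin flips. For consensus against the strong adversary in message-passing systems see~\cite{AAKS}. Weaker adversaries allow much faster shared-memory protocols, see for example~\cite{A12}.

\paragraph{Open problems.}
Our registers have a single writer but many readers, and we do not know whether $O(n)$ steps per process suffice when every register also has a single reader. The constants in our protocol are very large, and we have not tried to optimize them or the dependence of $C_\delta$ on $\delta$. Finally, the consensus protocol uses fresh registers in each round, so that its space is bounded only in expectation. It would be interesting to obtain the same step complexity in bounded space.

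\subsection{Proof Overview}\label{sec:overview}

We now define the coin of Theorem~\ref{thm:coin} and state the lemmas from which the theorem follows. The analysis has three parts. First, the sum of the earliest votes is nearly Gaussian. Second, almost all time stamps that matter are accurate. Third, accurate stamps allow every process to recover that sum up to a small error.

\paragraph{Parameters.}
Fix an integer $A\ge2$, which will be chosen large depending on $\delta$ only. Let $J=\lceil\log_2n\rceil$. For each \emph{level} $j\in\{0,\dots,J\}$ set
\[
 h_j=A(j+1)^2,\qquad \eps_j=h_j^{-3},\qquad b_j=\eps_j^{-4},\qquad g_j=\min\{h_j,h_{J-j}\}.
\]
Let $m_j$ be the smallest multiple of $b_j$ that is at least $2^jg_j^2$, and set
\[
 K_j=2^jm_j,\qquad w_j=K_j^{-1/2},\qquad r_j=\lceil b_jn2^{-j}\rceil,\qquad s_j=\lceil n/K_j\rceil .
\]
We will use repeatedly that $b_j$ increases with $j$ and that
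\begin{equation}\label{eq:param}
 w_j\le\frac{2^{-j}}{g_j}\le\frac1A,\qquad
 w_j^2\le\frac{2^{-j}}{b_j},\qquad
 \sum_{j=0}^J\frac1{h_j}\le\frac2A,\qquad
 \sum_{j=0}^J\frac1{g_j}\le\frac4A .
\end{equation}
A \emph{vote} $e$ consists of a level $j$, a sign $\xi_e\in\{-1,1\}$ and a \emph{stamp} $\sigma_e\ge0$. Its weight is $w_e=w_j$. The \emph{sum} and the \emph{variance} of a set $U$ of votes are
\[
 S(U)=\sum_{e\in U}w_e\xi_e\qquad\text{and}\qquad\var(U)=\sum_{e\in U}w_e^2 .
\]
A process works through the levels from $J$ down to $0$. At level $j$ it casts $m_j$ votes, of total variance $2^{-j}$, in $b_j$ \emph{batches} of equal size. The votes of a batch share one stamp.

\paragraph{The protocol.}
The register $R_p$ of process $p$ holds the votes of $p$ and a \emph{flag}. Initially there are no votes and the flag is not set. To \emph{probe} means to draw a uniformly random index $q\in\{1,\dots,n\}$ and then to read $R_q$. Probes are made one after the other, so an index is drawn only after the previous read. Process $p$ does the following.
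\begin{enumerate}
\item For $j=J,J-1,\dots,0$, perform $b_j$ batches of the following form.
 \begin{enumerate}
 \item \emph{Stamp.} Probe $r_j$ times. Let $X_i$ be the variance of the votes of levels at least $j$ in the register read by the $i$-th probe. Set $\sigma=(n/r_j)\sum_{i}X_i$.
 \item Repeat the following two actions $m_j/b_j$ times.

 \emph{Check.} Probe $s_j$ times. If one of these probes finds a set flag, go to item~2.

 \emph{Vote.} Draw a uniformly random sign. Then add to $R_p$ the vote with this sign, level $j$ and stamp $\sigma$.
 \end{enumerate}
\item Set the flag in $R_p$. Then read $R_1,\dots,R_n$. The votes found in this \emph{final pass} form the \emph{view} of $p$.
\item Set $B_0=1$. For $j=0,1,\dots,J$, let $I_j$ be the set of votes in the view that have level $j$ and a stamp less than $B_j$. If $j<J$, let $B_{j+1}$ be the number
 \begin{equation}\label{eq:budget}
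  \max\{0,\;B_j-\var(I_j)-5\eps_j\}
 \end{equation}
 rounded down to a multiple of $\eps_{j+1}$.
\item Let $\Sigma_p=\sum_{j=0}^JS(I_j)$. Return $1$ if $\Sigma_p\ge0$, and $-1$ otherwise.
\end{enumerate}
Note that $B_j$ always lies in the grid $\Gamma_j=\{0,\eps_j,2\eps_j,\dots,1\}$. The following lemma is a direct computation, which we carry out in Section~\ref{sec:cost}.

\begin{lemma}\label{lem:cost}
For fixed $A$, every process takes $O(n)$ steps in every execution, and the protocol can be implemented with registers of size polylogarithmic in $n$.
\end{lemma}

\paragraph{The analysis.}
By conditioning on its randomness we may take the adversary to be deterministic. We may also assume that it runs all $n$ processes to completion, because extending an execution does not change the values already returned. We write $o_A(1)$ for a quantity that tends to zero as $A\to\infty$, uniformly in $n$ and in the adversary.

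A vote is \emph{cast} when its sign is drawn and \emph{published} when it is written. At any time, each process has at most one vote that is cast but not published. For a vote $e$ of level at least $j$, let $\tau_j(e)$ be the variance of all votes of levels at least $j$ that were cast before $e$. Thus $\tau_j$ is a clock, and the stamp of a level-$j$ vote is an estimate of its reading. For $x\ge0$ define
\[
 F_j(x)=\{e:\ e\text{ has level at least }j\text{ and }\tau_j(e)<x\},\qquad
 E_j(x)=\{e\in F_j(x):\ e\text{ has level }j\}.
\]
The set $F_0(1)$ consists of the votes cast until the total variance reaches $1$. Its sum is nearly Gaussian, whatever the adversary does.

\begin{lemma}\label{lem:clt}
Let $Z$ be a standard Gaussian random variable. Then
\[
 \sup_{x\in\mathbb R}\big|\Prob(S(F_0(1))\le x)-\Prob(Z\le x)\big|=o_A(1).
\]
\end{lemma}

The purpose of item~3 is to recover this sum. If the stamps were exact, then the level-$0$ votes in $F_0(1)$ would be those with a stamp less than $1$. The rest of $F_0(1)$ has the form $F_1(y)$, where $y$ is about $1$ minus the variance of these votes. Its level-$1$ votes would be those with a stamp less than $y$, and so on. The point is that the stamp of a level-$j$ vote need not account for the levels $0,\dots,j-1$. Their variance may sit in very few registers, where a small sample would miss it.

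The stamps are of course not exact. There is sampling error, and the adversary can let a stamp grow stale. It can also inflate a stamp, by letting a process vote just before a probe reads its register. We call a level-$j$ vote $e$ \emph{misdated} if
\[
 \min\{\sigma_e,\tau_j(e)\}<1\qquad\text{and}\qquad|\sigma_e-\tau_j(e)|>\eps_j .
\]
Let $D_j$ be the set of misdated votes of level $j$. Let $N_j$ be the number of processes that compute, at level $j$, at least one stamp less than $1$.

\begin{lemma}\label{lem:stamps}
For every level $j$ we have $\E[\var(D_j)]\le800\,\eps_j^2$ and $\E[N_j]\le9\cdot2^j$.
\end{lemma}

There are $n$ different views, and at levels with small $j$ we cannot afford a union bound over all of them. The flags resolve this. Let $L_j$ be the number of level-$j$ votes with a stamp less than $1$ that are cast after $K_j$ flags have been set. If $K_j>n$, then $L_j=0$.

\begin{lemma}\label{lem:flags}
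For every level $j$ we have $\E[L_j]\le2\,\E[N_j]$.
\end{lemma}

So at level $j$ all processes but the first $K_j$ to set their flags see essentially the same relevant votes. Since $\log K_j=O(j+\log A)$ independently of $n$, the union bound becomes affordable. This leads to the last lemma.

\begin{lemma}\label{lem:recover}
With probability $1-o_A(1)$, every process $p$ satisfies
$|\Sigma_p-S(F_0(1))|\le5A^{-1/2}$.
\end{lemma}

\subsection{Technical preliminaries}

By~\eqref{eq:param}, the clock $\tau_j$ advances by at most $1/b_j\le\eps_j$ per vote. Hence, for real $x\le y$,
\begin{equation}\label{eq:window}
 \var\big(\{e:\ e\text{ has level at least }j\text{ and }x\le\tau_j(e)\le y\}\big)\le y-x+\eps_j .
\end{equation}
Moreover, suppose that the votes of levels at least $j$ cast before some time have variance at least $x\ge0$. Then all of $F_j(x)$ is cast before that time, and
\begin{equation}\label{eq:segment}
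 x\le\var(F_j(x))\le x+\eps_j .
\end{equation}

We call real coefficients $(c_e)$ \emph{predictable} if each $c_e$ is determined by the history just before the sign $\xi_e$ is drawn. The weight, the stamp and the clock readings of a vote are predictable. We use the following standard form of the Azuma--Hoeffding inequality.

\begin{lemma}\label{lem:azuma}
Let $(c_e)$ be predictable and let $\lambda,u>0$. With probability at least $1-2\exp(-\lambda^2/(2u))$, there is no time at which the votes cast so far satisfy both $|\sum c_e\xi_e|\ge\lambda$ and $\sum c_e^2\le u$.
\end{lemma}

\begin{proof}
Since $\cosh t\le \exp(t^2/2)$, the process $\exp(\theta\sum c_e\xi_e-\theta^2\sum c_e^2/2)$ is a nonnegative supermartingale starting at $1$. Apply the maximal inequality with $\theta=\lambda/u$ and with $\theta=-\lambda/u$.
\end{proof}

\section{Proofs}

We begin by deriving Theorems~\ref{thm:coin} and~\ref{thm:consensus} and Corollary~\ref{cor:multi} from the lemmas of Section~\ref{sec:overview}. The proofs of Lemmas~\ref{lem:clt}--\ref{lem:recover} follow.

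\subsection{Proof of Theorem~\ref{thm:coin}}

Let $z\in\{-1,1\}$. If $z\,S(F_0(1))>5A^{-1/2}$ and the event of Lemma~\ref{lem:recover} occurs, then every process returns $z$. By Lemmas~\ref{lem:clt} and~\ref{lem:recover}, this has probability at least
\[
 \Prob(Z>5A^{-1/2})-o_A(1)=1/2-o_A(1).
\]
Choose $A$ so large that the last error term is at most $\delta$. The bounds on the steps and on the register size are given by Lemma~\ref{lem:cost}.

\subsection{Proof of Theorem~\ref{thm:consensus}}

The reduction is the standard one~\cite{AH}, written with the adopt--commit procedure of Gafni~\cite{Gafni}. We include it to show that it needs only single-writer registers. Each round $\rho=1,2,\dots$ has its own instance of the coin of Theorem~\ref{thm:coin} with $\delta=1/6$. It also has two arrays $\mathsf{First}_\rho$ and $\mathsf{Second}_\rho$, each with one initially empty register per process. A process $p$ holds a preference $x$, initially its input, and executes round $\rho$ as follows.
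\begin{enumerate}
\item Write $x$ to $\mathsf{First}_\rho[p]$ and read the whole array. Set $y=x$ if all nonempty entries read are equal to $x$, and $y=\bot$ otherwise.
\item Write $y$ to $\mathsf{Second}_\rho[p]$ and read the whole array. If all nonempty entries read are equal to the same $z\in\{-1,1\}$, decide $z$. Otherwise, if some entry read is a value $z\in\{-1,1\}$, set $x=z$. Otherwise, run the coin of round $\rho$ and let $x$ be its result.
\end{enumerate}

Let $z_\rho$ be the first value written to $\mathsf{First}_\rho$. Every process that reads the array sees this value, so only $z_\rho$ and $\bot$ can be written to $\mathsf{Second}_\rho$. Similarly, every process that reads $\mathsf{Second}_\rho$ sees the first value written there. If that value is $\bot$, then nobody decides in round $\rho$. If it is $z_\rho$, then everybody who completes the round decides or adopts $z_\rho$. Also, as long as only one value has been written to $\mathsf{First}_\rho$, everybody who completes round $\rho$ decides that value.

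Consequently, if $\rho$ is the smallest round in which somebody decides, then all decisions are made in rounds $\rho$ and $\rho+1$ and are equal to $z_\rho$. If all processes that have started have the same input, then only this input can be decided. So the protocol solves consensus.

Let $\mathcal F_\rho$ be the event that both values are written to $\mathsf{First}_\rho$. If it does not occur, then nobody enters round $\rho+1$. A process runs the coin of round $\rho$ only if its own $y$ is $\bot$, and hence only after $\mathcal F_\rho$ has occurred. Moreover, $\mathcal F_{\rho+1}$ requires that this coin returns $-z_\rho$ to some process. In particular, $\mathcal F_{\rho+1}\subseteq\mathcal F_\rho$.

Condition on the history up to the moment when $\mathcal F_\rho$ occurs, and fix the outcomes of all draws outside the coin of round $\rho$. Then $z_\rho$ is fixed and no event of this coin has taken place. The order of its future events is chosen by a strong adversary for the coin. Theorem~\ref{thm:coin} thus gives $\Prob(\mathcal F_{\rho+1})\le\frac23\Prob(\mathcal F_\rho)$. So the probability that some process enters round $2k+2$ is at most $\Prob(\mathcal F_{2k+1})\le(2/3)^{2k}\le2^{-k}$. As a round costs each process $O(n)$ steps in the worst case, the theorem follows.

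\subsection{Proof of Corollary~\ref{cor:multi}}

We use the usual tournament. Place the processes at the leaves of a balanced binary tree. Every process climbs to the root and carries a value, initially its input. At an inner node $u$ it writes its value to a register of its own that is reserved for $u$. It then runs the protocol of Theorem~\ref{thm:consensus} for the $n_u$ processes below $u$, using as input the child from which it came. Finally, it reads the registers at $u$ of the processes below the chosen child and adopts a value found there. There is such a value, since some process coming from that child has started the binary protocol.

By induction, all processes leave $u$ with the same value, and it is the input of a process that has started. The expected cost at $u$ is $O(n_u)$, and the numbers $n_u$ along a path to the root add up to $O(n)$.

\subsection{Proof of Lemma~\ref{lem:clt}}

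We use Lindeberg's replacement method. Let $\phi$ be a bounded smooth function with bounded first three derivatives, and put $\Psi(x,u)=\E[\phi(x+\sqrt u\,Z)]$. For $w>0$ with $w^2\le u$ we have $\Psi(x,u)=\E[\Psi(x+wZ,u-w^2)]$. A uniform sign $\xi$ has the same first two moments as $Z$, so Taylor's theorem gives
\begin{equation}\label{eq:lindeberg}
 \big|\E[\Psi(x+w\xi,u-w^2)]-\Psi(x,u)\big|\le\frac{1+\E|Z|^3}{6}\,\|\phi'''\|_\infty w^3\le\|\phi'''\|_\infty w^3 .
\end{equation}
The first process to set its flag has not seen another flag, so it has completed all levels. Its votes alone have variance at least $1$. All weights are at most $1/A$, and therefore $1\le\var(F_0(1))\le u_0:=1+A^{-2}$.

Let $S_t$ and $v_t$ be the sum and the variance of the votes of $F_0(1)$ cast up to time $t$. Both the weight of a vote and its membership in $F_0(1)$ are predictable. So we can apply~\eqref{eq:lindeberg} to $\Psi(S_t,u_0-v_t)$ at each such vote, conditionally on the history. The number of votes is bounded, and $\sum_{e\in F_0(1)}w_e^3\le2/A$. Hence the expectation of the final value of $\Psi(S_t,u_0-v_t)$ differs from $\Psi(0,u_0)$ by at most $2\|\phi'''\|_\infty/A$.

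The final value is within $\|\phi'\|_\infty/A$ of $\phi(S(F_0(1)))$, and $\Psi(0,u_0)$ is within $\|\phi'\|_\infty/A$ of $\E[\phi(Z)]$. Thus
\[
 \big|\E[\phi(S(F_0(1)))]-\E[\phi(Z)]\big|\le\frac2A\big(\|\phi'\|_\infty+\|\phi'''\|_\infty\big).
\]
Now bound the indicator function of a half-line from above and below by smooth functions that agree with it outside an interval of length $A^{-1/4}$ and whose $i$-th derivatives are $O(A^{i/4})$. This shows that the supremum in the lemma is $O(A^{-1/4})$.

\subsection{Proof of Lemma~\ref{lem:stamps}}

Fix $j$ and abbreviate $a=2^{-j}$, $\eps=\eps_j$, $b=b_j$ and $r=r_j$. Then
\[
 \eps\le1/8,\qquad b=\eps^{-4},\qquad r\ge abn .
\]
In this proof all batches are batches of level $j$. Each has variance at most $a/b$. Let $f_q(t)$ be the variance of the votes of levels at least $j$ that are in $R_q$ at time $t$, and let $P(t)=\sum_qf_q(t)$. The functions $f_q$ are nondecreasing and bounded by $2a$. Let $V(t)$ be the variance of the votes of levels at least $j$ cast up to time $t$. We claim that
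\begin{equation}\label{eq:pending}
 P(t)\le V(t)\le P(t)+\frac{2P(t)+1}{b}.
\end{equation}
Indeed, if $q$ has an unpublished vote of level $i$ with $j\le i<J$, then it has published all its votes of level $i+1$. So $f_q(t)\ge2^{-i-1}$, and by~\eqref{eq:param} the unpublished vote has variance at most $2^{-i}/b\le2f_q(t)/b$. The unpublished votes of level $J$ have total variance at most $n2^{-J}/b\le1/b$.

A batch \emph{starts} with the draw for its first probe. We write $P_0$ for the value of $P$ at that time.

\medskip\noindent
\underline{1. Small stamps are unlikely when $P_0\ge2$.}
Condition on the history before the start of a batch with $P_0\ge2$. The indices $q_1,\dots,q_r$ of its stamp probes are independent and uniform. Whatever the adversary does, $X_i$ is at least the value of $f_{q_i}$ at the start of the batch. These lower bounds, divided by $2a$, are independent variables in $[0,1]$. Their sum has mean $\mu=rP_0/(2an)\ge bP_0/2$, and $\sigma<1$ forces it to be less than $\mu/2$. By the Chernoff bound, the conditional probability of $\sigma<1$ is at most
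\begin{equation}\label{eq:chernoff}
 \exp(-\mu/8)\le \exp(-bP_0/16).
\end{equation}
All votes of such a batch have $\tau_j\ge2$, so they can be misdated only if $\sigma<1$.

\medskip\noindent
\underline{2. Late processes.}
Rank the processes that reach level $j$ by the start of their first batch. Call a process \emph{early} if its rank is at most $8/a$, and \emph{late} otherwise. If $j=J$, then there are no late processes, since $n\le1/a$. If $j<J$, then every process publishes variance $a/2$ at level $j+1$ before it reaches level $j$. So all batches of the process of rank $i$ have $P_0\ge ia/2$, which exceeds $4$ if the process is late. By~\eqref{eq:chernoff}, the expected number of batches of late processes with $\sigma<1$ is at most
\[
 b\sum_{i>8/a}\exp(-abi/32)\le b\int_{8/a}^\infty \exp(-abx/32)\,dx=\frac{32}{a}\exp(-b/4).
\]
This is less than $1/a$, which proves $\E[N_j]\le9/a$. It also shows that the late processes contribute at most $(32/b)\exp(-b/4)$ to $\E[\var(D_j)]$.

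\medskip\noindent
\underline{3. Three types of batches.}
The early processes perform at most $8b/a$ batches. We index them by the rank of the process and their number within the level, and we split them into three types.

The first type has $P_0\ge2$. By~\eqref{eq:chernoff}, these batches contribute at most $8\exp(-b/8)$ to $\E[\var(D_j)]$.

A batch is \emph{slow} if $P_0<2$ and $P$ grows by more than $\eps/4$ while the batch is executed. The batches of one process occupy disjoint time intervals, and $P<2$ at the start of its last slow batch. So it has at most $8/\eps+1\le9/\eps$ slow batches. The slow batches of the early processes therefore have total variance at most
\[
 \frac8a\cdot\frac9\eps\cdot\frac ab=72\eps^3 .
\]

The remaining batches of early processes are \emph{fast}. During a fast batch, $P$ stays in $[P_0,P_0+\eps/4]$ and thus below $3$. By~\eqref{eq:pending} and $7/b\le\eps/4$, each of its votes has $\tau_j\in[P_0,P_0+\eps/2]$.

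For any batch of an early process, let $u_i$ be the time at which the index $q_i$ of its $i$-th stamp probe is drawn. Put $Y_i=f_{q_i}(u_i)\le X_i$ and
\[
 G=\frac1r\sum_{i=1}^r\big(nY_i-P(u_i)\big)\ind_{\{P(u_i)<3\}},\qquad
 H=\frac nr\sum_{i=1}^r(X_i-Y_i).
\]
Here $G$ is the sampling error, and $H$ is what the adversary adds between the draws and the reads. For a fast batch,
\[
 \sigma=\frac1r\sum_{i=1}^rP(u_i)+G+H,
\]
and the first term lies in $[P_0,P_0+\eps/4]$. Hence a fast batch contains a misdated vote only if $|G|>\eps/4$ or $H>\eps/4$.

\medskip\noindent
\underline{4. The sampling error.}
Given the history before the draw of $q_i$, the variable $nY_i$ has mean $P(u_i)$ and second moment $n\sum_qf_q(u_i)^2\le2anP(u_i)$. So the terms of $G$ are martingale differences, and $\E[G^2]\le6an/r\le6/b$. (For an index whose batch is never started we put $G=0$.) Chebyshev's inequality gives
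\[
 \Prob(|G|>\eps/4)\le\frac{96}{b\eps^2}=96\eps^2 .
\]
Thus the batches with $|G|>\eps/4$ have expected total variance at most $(8b/a)\cdot(a/b)\cdot96\eps^2=768\eps^2$.

\medskip\noindent
\underline{5. The adversarial error.}
One write can inflate many stamps only if many probes are waiting to read the same register. We show that this is rare. Consider only the level-$j$ stamp probes of early processes. There are at most $8br/a$ of them. Call such a probe \emph{open} between its draw and its read. A \emph{collision} is an unordered pair of these probes that have the same index and are open at a common time. Every process has at most one open probe, so at most $8/a$ probes are open when a new index is drawn. The expected number of collisions is therefore at most
\begin{equation}\label{eq:collisions}
 \frac{8br}{a}\cdot\frac{8}{an}=\frac{64\,br}{a^2n}.
\end{equation}

Let $\omega$ range over the writes that increase some $f_q$ and after which $P<3$. Let $\Delta_\omega$ be the increase, and let $\kappa_\omega$ be the number of open probes with index $q$ at that time. Then
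\[
 \sum_\omega\Delta_\omega\le3\qquad\text{and}\qquad
 \sum_{\text{fast batches}}H\le\frac nr\sum_\omega\Delta_\omega\kappa_\omega .
\]
Each $f_q$ increases by at most $2a$ altogether, so every collision contributes at most $2a$ to $\sum_\omega\Delta_\omega\binom{\kappa_\omega}{2}$. By~\eqref{eq:collisions},
\[
 \E\Big[\sum_\omega\Delta_\omega\kappa_\omega(\kappa_\omega-1)\Big]\le\frac{256\,br}{an}.
\]
Every integer $\kappa\ge0$ satisfies $\kappa\le1+\sqrt{\kappa(\kappa-1)}$. The Cauchy--Schwarz inequality and $r\ge abn$ now yield
\[
 \E\Big[\sum_{\text{fast batches}}H\Big]\le\frac nr\bigg(3+\sqrt{\frac{768\,br}{an}}\bigg)\le\frac{3}{ab}+\frac{\sqrt{768}}{a}\le\frac{31}{a}.
\]
Since $H\ge0$, the expected number of fast batches with $H>\eps/4$ is at most $124/(a\eps)$. Their expected total variance is at most $124/(b\eps)=124\eps^3$.

\medskip\noindent
Adding all contributions and using $\eps\le1/8$ and $b=\eps^{-4}$, we obtain
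\[
 \E[\var(D_j)]\le\frac{32}{b}\exp(-b/4)+8\exp(-b/8)+72\eps^3+768\eps^2+124\eps^3\le800\eps^2 .
\]

\subsection{Proof of Lemma~\ref{lem:flags}}

We may assume $K_j\le n$. For a process $p$, let $\theta_p$ be the first time at which $K_j$ flags are set and $p$ has computed a level-$j$ stamp less than $1$. This is a stopping time, and it is finite for at most $N_j$ processes. All votes of $p$ that are counted in $L_j$ are cast after $\theta_p$.

Between any two level-$j$ votes that $p$ casts after $\theta_p$, it performs a complete check without finding a set flag. Flags are never cleared. So, given the history before the check, this has probability at most $(1-K_j/n)^{s_j}\le\exp(-1)$. Given the history up to $\theta_p<\infty$, the probability that $p$ casts at least $i$ further votes of level $j$ is therefore at most $\exp(-(i-1))$. The expected number of these votes is less than $2$, and hence
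\[
 \E[L_j]\le2\sum_p\Prob(\theta_p<\infty)\le2\,\E[N_j].
\]

\subsection{Proof of Lemma~\ref{lem:recover}}

Let $p_1,\dots,p_n$ be the processes in the order in which they set their flags, and let $t_1<\dots<t_n$ be the corresponding times. Let $U_k$ be the set of all votes that are cast before $p_k$, in its final pass, reads the register of their owner. It contains all votes cast before $t_k$. The view of $p_k$ is obtained from $U_k$ by removing at most one vote per process.

For a level $j$, let $\mathcal U_j$ consist of the sets $U_k$ with $k\le\min\{K_j,n\}$. If $K_j<n$, we also include the set $U^{(j)}$ of all votes cast before $t_{K_j}$. Membership in each of these sets is predictable: when a vote is cast, the history tells whether the $k$-th flag has been set and which registers $p_k$ has read since. For a set $U$ of votes and $x\in\Gamma_j$ define
\[
 Q_j(U,x)=\sum_{e\in U\text{ of level }j}w_j\,\xi_e\big(\ind_{\{\sigma_e<x\}}-\ind_{\{\tau_j(e)<x\}}\big).
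\]

\medskip\noindent
\underline{1. A good event.}
We show that the following statements hold together with probability $1-o_A(1)$.
\begin{enumerate}
\item[(a)] For all $j$, we have $\var(D_j)\le\eps_j$ and $N_jw_j^2\le\eps_j$.
\item[(b)] $\sum_jw_j(N_j+L_j)\le A^{-1/2}$.
\item[(c)] For all $j$, all $x\in\Gamma_j$ and all $U\in\mathcal U_j$, we have $|Q_j(U,x)|\le1/h_j$.
\item[(d)] For all $j<J$, all $x\in\Gamma_{j+1}$ and all $y\in[x,x+12\eps_j]$, we have
\[
 |S(F_{j+1}(y))-S(F_{j+1}(x))|\le1/h_j .
\]
\end{enumerate}
By Lemma~\ref{lem:stamps} and~\eqref{eq:param} we have $\E[N_jw_j^2]\le9\eps_j^4$. So Markov's inequality shows that (a) fails with probability at most $\sum_j(800\eps_j+9\eps_j^3)=o_A(1)$. By Lemmas~\ref{lem:stamps} and~\ref{lem:flags} and~\eqref{eq:param}, the sum in (b) has expectation at most $\sum_j27/g_j\le108/A$. So (b) fails with probability at most $108A^{-1/2}$.

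For $x\in\Gamma_j$, let $M_j(x)$ be the set of level-$j$ votes for which exactly one of $\sigma_e$ and $\tau_j(e)$ is less than $x$. As $x\le1$, such a vote is misdated or satisfies $|\tau_j(e)-x|\le\eps_j$. By~\eqref{eq:window}, statement (a) implies
\begin{equation}\label{eq:mismatch}
 \var(M_j(x))\le4\eps_j\qquad\text{for all $j$ and all }x\in\Gamma_j .
\end{equation}
For fixed $j$ and $x$ and a fixed member of $\mathcal U_j$, the coefficients of the signs in $Q_j(U,x)$ are predictable, and their squares add up to at most $\var(M_j(x))$. Apply Lemma~\ref{lem:azuma} with $\lambda=1/h_j$ and $u=4\eps_j$. The probability that (a) holds and (c) fails is at most
\begin{equation}\label{eq:unionc}
 \sum_{j}(K_j+1)(h_j^3+1)\cdot2\exp(-h_j/8).
\end{equation}

For (d), fix $j$ and $x$. Let $c_e=w_e$ if $e$ has level at least $j+1$ and $x\le\tau_{j+1}(e)<x+12\eps_j$, and let $c_e=0$ otherwise. These coefficients are predictable, and $\sum c_e^2\le13\eps_j$ by~\eqref{eq:window}. Each difference in (d) is a partial sum of $\sum c_e\xi_e$ in the order of casting. By Lemma~\ref{lem:azuma}, statement (d) fails with probability at most
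\begin{equation}\label{eq:uniond}
 \sum_{j<J}(h_{j+1}^3+1)\cdot2\exp(-h_j/26).
\end{equation}
We have $h_{j+1}\le4h_j$ and $K_j\le4^jh_j^2+2^jb_j\le2\cdot4^jh_j^{12}$. For $A\ge6$ we also have $4^j\le\exp(h_j/16)$. The $h_j$ are distinct integers, all at least $A$. So both~\eqref{eq:unionc} and~\eqref{eq:uniond} are $O(\sum_{h\ge A}h^{15}\exp(-h/26))=o_A(1)$.

\medskip\noindent
From now on we assume (a)--(d), and the rest of the proof is deterministic. Fix a process $p=p_k$, and let $B_j$ and $I_j$ be the quantities that it computes. The numbers $B_j$ depend on the whole execution, but this is harmless because (c), (d) and~\eqref{eq:mismatch} hold at all grid points. Let $V_j$ be the variance of the votes of levels at least $j$ that are cast before $t_1$. Along with our estimates we prove by induction that
\begin{equation}\label{eq:invariant}
 B_j\le V_j .
\end{equation}
This is true for $j=0$, since $p_1$ completes all levels before $t_1$.

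\medskip\noindent
\underline{2. The selected votes of one level.}
Assume~\eqref{eq:invariant} for some $j$ and write $x=B_j$. Then all of $F_j(x)$ is cast before $t_1$, so $E_j(x)\subseteq U_k$, and~\eqref{eq:segment} holds. Let
\[
 I'=\{e\in U_k:\ e\text{ has level }j\text{ and }\sigma_e<x\}.
\]
We have $I_j\subseteq I'$. The set $I'\setminus I_j$ contains at most one vote per process, and these votes have stamps less than $1$. Hence $|I'\setminus I_j|\le N_j$. Since $E_j(x)\subseteq U_k$, the symmetric difference of $I'$ and $E_j(x)$ is contained in $M_j(x)$. So (a) and~\eqref{eq:mismatch} give
\begin{equation}\label{eq:varclose}
 |\var(I_j)-\var(E_j(x))|\le5\eps_j .
\end{equation}
The inclusion $E_j(x)\subseteq U_k$ also gives $S(I')-S(E_j(x))=Q_j(U_k,x)$. If $k\le K_j$, then this is at most $1/h_j$ in absolute value by (c). If $k>K_j$, then $U^{(j)}\subseteq U_k$. A level-$j$ vote in $U_k\setminus U^{(j)}$ is cast after $t_1$ and so has $\tau_j\ge x$. It contributes to $Q_j(U_k,x)$ only if its stamp is less than $x\le1$, and then it is counted in $L_j$. Thus $|Q_j(U_k,x)|\le|Q_j(U^{(j)},x)|+w_jL_j$. In both cases,
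\begin{equation}\label{eq:sumclose}
 |S(I_j)-S(E_j(x))|\le\frac1{h_j}+w_j(N_j+L_j).
\end{equation}

\medskip\noindent
\underline{3. Passing to the next level.}
Suppose in addition that $j<J$. The set $F_j(x)\setminus E_j(x)$ is an initial segment, in the order of casting, of the votes of levels at least $j+1$. Therefore
\[
 F_j(x)\setminus E_j(x)=F_{j+1}(y),\qquad\text{where}\quad y=\var(F_j(x))-\var(E_j(x))\ge0 .
\]
All these votes are cast before $t_1$, so $y\le V_{j+1}$. By~\eqref{eq:segment} and~\eqref{eq:varclose},
\[
 y-11\eps_j\le x-\var(I_j)-5\eps_j\le y .
\]
As $y\ge0$, the number~\eqref{eq:budget} satisfies the same two bounds. Rounding it down loses less than $\eps_{j+1}\le\eps_j$. Hence
\[
 y-12\eps_j\le B_{j+1}\le y\le V_{j+1},
\]
which proves~\eqref{eq:invariant} for $j+1$. Moreover, (d) gives $|S(F_{j+1}(y))-S(F_{j+1}(B_{j+1}))|\le1/h_j$. We combine this with~\eqref{eq:sumclose} and the identity $S(F_j(x))=S(E_j(x))+S(F_{j+1}(y))$ to obtain
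\begin{equation}\label{eq:telescope}
 \big|S(F_j(B_j))-S(F_{j+1}(B_{j+1}))-S(I_j)\big|\le\frac2{h_j}+w_j(N_j+L_j).
\end{equation}

\medskip\noindent
\underline{4. Summation.}
For $j=J$ we have $F_J(x)=E_J(x)$, so~\eqref{eq:sumclose} shows that~\eqref{eq:telescope} remains true with the term $S(F_{J+1}(B_{J+1}))$ replaced by $0$. Summing over $j=0,\dots,J$ and using $B_0=1$, (b) and~\eqref{eq:param}, we conclude that
\[
 |S(F_0(1))-\Sigma_p|\le\frac4A+A^{-1/2}\le5A^{-1/2}.
\]
Since $p$ was arbitrary, this proves the lemma.

\section{The Cost of the Protocol}\label{sec:cost}

It remains to prove Lemma~\ref{lem:cost}. In this section the implied constants depend on $A$.

\medskip\noindent
\emph{Steps.} At level $j$ a process performs at most $b_jr_j$ reads for stamps, $m_js_j$ reads for checks and $m_j$ writes. By the choice of the parameters and since $2^J\le2n$,
\[
 b_jr_j\le b_j^2\,2^{-j}n+b_j,\qquad
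 m_js_j\le2^{-j}n+m_j,\qquad
 m_j\le2\,h_{J-j}^2\,2^{-(J-j)}n+b_j,
\]
and $b_j\le2\,b_j2^{-j}n$. The numbers $h_i$ and $b_i$ are polynomials in $i$ that do not depend on $n$. Hence the series $\sum_ib_i^22^{-i}$ and $\sum_ih_i^22^{-i}$ converge, and all levels together take $O(n)$ steps. Setting the flag and the final pass take $n+1$ further steps.

\medskip\noindent
\emph{Register size.} A stored stamp of level $j$ is used only to test whether it is less than a point of $\Gamma_j$. So, apart from the flag, it suffices to store three integers for each batch: the number of its published votes, the sum of their signs, and $\min\{\lfloor\sigma/\eps_j\rfloor,1/\eps_j\}$. Each of them has $O(\log n)$ bits. A process has at most $\sum_{j\le J}b_j=O(\log^{25}n)$ batches, so its register has polylogarithmic size.

\begin{thebibliography}{99}

\bibitem{Abrahamson}
K.~Abrahamson.
On achieving consensus using a shared memory.
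In \emph{Proc.\ 7th ACM Symposium on Principles of Distributed Computing (PODC)}, 1988.

\bibitem{AAKS}
D.~Alistarh, J.~Aspnes, V.~King, and J.~Saia.
Communication-efficient randomized consensus.
In \emph{Proc.\ 28th International Symposium on Distributed Computing (DISC)}, 2014.

\bibitem{A93}
J.~Aspnes.
Time- and space-efficient randomized consensus.
\emph{Journal of Algorithms}, 14(3), 1993.

\bibitem{A98}
J.~Aspnes.
Lower bounds for distributed coin-flipping and randomized consensus.
\emph{Journal of the ACM}, 45(3), 1998.

\bibitem{survey}
J.~Aspnes.
Randomized protocols for asynchronous consensus.
\emph{Distributed Computing}, 16(2--3), 2003.

\bibitem{A12}
J.~Aspnes.
Faster randomized consensus with an oblivious adversary.
In \emph{Proc.\ 31st ACM Symposium on Principles of Distributed Computing (PODC)}, 2012.

\bibitem{AAC}
J.~Aspnes, H.~Attiya, and K.~Censor.
Randomized consensus in expected $O(n\log n)$ individual work.
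In \emph{Proc.\ 27th ACM Symposium on Principles of Distributed Computing (PODC)}, pages 325--334, 2008.

\bibitem{AsC}
J.~Aspnes and K.~Censor.
Approximate shared-memory counting despite a strong adversary.
\emph{ACM Transactions on Algorithms}, 6(2), 2010.

\bibitem{AH}
J.~Aspnes and M.~Herlihy.
Fast randomized consensus using shared memory.
\emph{Journal of Algorithms}, 11(3), 1990.

\bibitem{AW}
J.~Aspnes and O.~Waarts.
Randomized consensus in expected $O(n\log^2n)$ operations per processor.
\emph{SIAM Journal on Computing}, 25(5):1024--1044, 1996. Preliminary version in FOCS 1992.

\bibitem{AC}
H.~Attiya and K.~Censor.
Tight bounds for asynchronous randomized consensus.
\emph{Journal of the ACM}, 55(5), 2008.

\bibitem{BenOr}
M.~Ben-Or.
Another advantage of free choice: Completely asynchronous agreement protocols.
In \emph{Proc.\ 2nd ACM Symposium on Principles of Distributed Computing (PODC)}, 1983.

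\bibitem{BR}
G.~Bracha and O.~Rachman.
Randomized consensus in expected $O(n^2\log n)$ operations.
In \emph{Proc.\ 5th International Workshop on Distributed Algorithms (WDAG)}, 1991.

\bibitem{FLP}
M.~J. Fischer, N.~A. Lynch, and M.~S. Paterson.
Impossibility of distributed consensus with one faulty process.
\emph{Journal of the ACM}, 32(2), 1985.

\bibitem{Gafni}
E.~Gafni.
Round-by-round fault detectors: Unifying synchrony and asynchrony.
In \emph{Proc.\ 17th ACM Symposium on Principles of Distributed Computing (PODC)}, 1998.

\bibitem{LA}
M.~C. Loui and H.~H. Abu-Amara.
Memory requirements for agreement among unreliable asynchronous processes.
\emph{Advances in Computing Research}, 4, 1987.

\bibitem{SSW}
M.~Saks, N.~Shavit, and H.~Woll.
Optimal time randomized consensus -- making resilient algorithms fast in practice.
In \emph{Proc.\ 2nd ACM--SIAM Symposium on Discrete Algorithms (SODA)}, 1991.

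\end{thebibliography}

\end{document}
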